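\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\G}{\mathcal G}
\renewcommand{\O}{\mathrm O}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Gauge transformations and the Berger conjecture]{On gauge transformations and the Berger conjecture for complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C22, 58E10, 55P35.}
\keywords{Besse manifolds, Zoll metrics, Berger conjecture, gauge group, equivariant Morse theory.}

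\begin{abstract}
Let $M$ be a simply connected Riemannian manifold all of whose geodesics are closed. Berger conjectured that all prime closed geodesics of $M$ have the same length. We prove this when $M$ is homotopy equivalent to $\CP^n$ with $2\le n\le5$, and for every $n$ under an arithmetic assumption on the lengths. Together with the theorem of Radeschi and Wilking on spheres, this settles the conjecture in dimensions $4,5,6,7,9,10$ and $11$. The proof lifts loops to a circle bundle over $M$ and studies how time reversal interacts with the gauge group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a \emph{Besse manifold}, that is, a closed connected Riemannian manifold all of whose geodesics are closed. By a theorem of Wadsley \cite{Wa} the geodesics have a least common period $L$. Thus every prime closed geodesic has length $L/m$ for some integer $m\ge1$, called its \emph{multiplicity}. The manifold is \emph{Zoll} if all multiplicities are equal to one. Lens spaces show that a Besse manifold need not be Zoll. The \emph{Berger conjecture} asserts that every simply connected Besse manifold is Zoll.

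A simply connected Besse manifold has the integral cohomology ring of a sphere or of a complex, quaternionic or octonionic projective space (the Bott--Samelson theorem, see \cite[Chapter 7]{Be} and \cite{Mc}). The conjecture therefore splits into four cases. Gromoll and Grove \cite{GG} proved it for $S^2$, and Radeschi and Wilking \cite{RW} for topological spheres of dimension at least four; for dimension three see \cite{Di}. We are not aware of any simply connected manifold other than a sphere for which it was known. Any proof has to use the reversibility of the metric, because the Finsler examples of Katok and Ziller \cite{Zi83} violate the conclusion, on $\CP^n$ as well as on spheres.

Our main result concerns the complex projective case.

\begin{thm}\label{thm:main}
Every Besse manifold which is homotopy equivalent to $\CP^n$, with $2\le n\le5$, is Zoll.
\end{thm}

\begin{cor}\label{cor:main}
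Every simply connected Besse manifold of dimension $4$, $5$, $6$, $7$, $9$, $10$ or $11$ is Zoll. The same holds in dimension $8$, unless the manifold has the cohomology ring of the quaternionic projective plane.
\end{cor}

For arbitrary $n$ we obtain the following statement. It shows, for instance, that the prime closed geodesics cannot have exactly two different lengths.

\begin{thm}\label{thm:main2}
A Besse manifold homotopy equivalent to $\CP^n$, $n\ge2$, is Zoll if one of the following conditions holds:
\begin{enumerate}[i)]
\item Every multiplicity greater than one is a prime power.
\item Any two different multiplicities are coprime.
\end{enumerate}
\end{thm}

\begin{rem}
We do not prove the conjecture for $\CP^n$, $n\ge6$, without an assumption on the multiplicities. The only missing step is to remove the prime power hypothesis from Lemma \ref{lem:primepower}. Our argument needs a class in $H^2(M;\Z)$ and says nothing about the quaternionic and octonionic cases.
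\end{rem}

The starting point is the method which Asselle and Schm\"aschke \cite{AS} developed for closed magnetic geodesics. They replace loops in $M$ by loops in a principal bundle $Q\to M$ and work modulo gauge transformations, keeping track of the amount by which a gauge transformation shifts the integral of the gauge field. We take for $Q$ the circle bundle whose Euler class generates $H^2(M;\Z)$, and we divide only by gauge transformations of even degree. This gives a double cover of the loop space of $M$ on which time reversal still acts. The anti-invariant cohomology of this cover vanishes, a phenomenon exploited for a different purpose in \cite{AFO}. We deduce that every critical manifold of the energy is invariant under time reversal, and we compute the sign by which time reversal acts on the orientation of its negative bundle. A second computation of that sign, based on the periodicity of the linearized flow, then determines the Morse indices modulo four. For $\CP^2$ this already proves the conjecture.

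The Morse-theoretic framework and the use of the $\O(2)$-action come from \cite{Hi} and \cite{RW}, and we rely on the perfectness theorem of \cite{RW}. The second sign computation is modelled on the comparison of orientations in Viterbo's theorem \cite{Kr,Ab}.

The paper is organized as follows.
\begin{itemize}
\item In Section \ref{s:besse} we collect the facts about Besse manifolds that we need.
\item In Section \ref{s:gauge} we construct the double cover of the loop space.
\item In Section \ref{s:reversal} we determine the action of time reversal on the critical manifolds.
\item In Section \ref{s:standard} we give a cohomological criterion for $M$ to be Zoll.
\item In Section \ref{s:proofs} we prove Theorems \ref{thm:main} and \ref{thm:main2} and Corollary \ref{cor:main}.
\item Appendix \ref{app} contains the second sign computation.
\end{itemize}

\section{Besse manifolds}\label{s:besse}

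From now on $M$ is a Besse manifold homotopy equivalent to $\CP^n$, $n\ge2$, and $x$ is a generator of $H^2(M;\Z)$. Cohomology has rational coefficients unless stated otherwise. In Poincar\'e series and graded traces, a class of degree $2j$ or $2j+1$ is recorded by $t^j$; each space to which we apply this convention is concentrated in degrees of one parity. We write
\[
[k]=1+t+\dots+t^{k-1},\qquad [k]_{t^2}=1+t^2+\dots+t^{2k-2}.
\]

\subsection{Strata}
Let $X$ be the unit tangent bundle of $M$. It is simply connected, and the Gysin sequence gives
\begin{equation}\label{eq:HX}
H^{\rm even}(X;\Z)=\Z[x]/\big(x^{n+1},(n+1)x^n\big).
\end{equation}
The geodesic flow defines an effective, locally free action of $\T=\R/L\Z$ on $X$. A \emph{stratum} is a connected component of the fixed set $X^g$ of some $g\in\T$. It is \emph{proper} if it is different from $X$.

Time reversal $R(v)=-v$ conjugates the flow to its inverse. It acts freely on $X/\T$, since a geodesic which is a reparametrization of its own reverse would have zero velocity somewhere.

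Through normal Jacobi fields, the linearized flow acts on the symplectic vector bundle $\Xi\to X$ with fibres $\Xi_v=v^\perp\oplus v^\perp$. Time reversal acts on $\Xi$ by the antisymplectic isometry $(v;\xi,\eta)\mapsto(-v;\xi,-\eta)$.

\begin{lem}\label{lem:unitary}
There is a smooth field $\Psi$ of positive definite symplectic automorphisms of $\Xi$, commuting with $R$, such that the linearized flow preserves the norm $\zeta\mapsto|\Psi^{-1}\zeta|$.
\end{lem}
\begin{proof}
The linearized flow and $R$ generate an action of $\O(2)$ on $\Xi$ which preserves the symplectic form up to sign. Averaging a metric and taking the polar decomposition gives an invariant metric compatible with the symplectic form. Write it as $\langle\Psi^{-2}\cdot,\cdot\rangle$ with $\Psi$ positive definite. Both metrics are compatible and $R$-invariant, so $\Psi$ is symplectic and commutes with $R$.
\end{proof}

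Hence the linearized Poincar\'e map of each closed geodesic is symplectically conjugate to a unitary map, and its fixed space is symplectic. Every stratum $Y$ is therefore a contact submanifold, and $Y/\T$ is a closed symplectic orbifold. We put
\[
r(Y)=\tfrac12\dim (Y/\T),\qquad \nu(Y)=2n-1-r(Y),\qquad A_Y=H^*(Y/\T).
\]
The algebra $A_Y$ satisfies Poincar\'e duality. The Euler class $u\in H^2(X/\T)$ is a non-zero multiple of the class of the symplectic form. Thus $u^{r(Y)}\ne0$ in $A_Y$, and $Ru=-u$.

\subsection{The energy functional}
Let $\Lambda=W^{1,2}(S^1,M)$, let $M\subset\Lambda$ be the constant loops, and let $\Lambda^b$ be the sublevel sets of the energy. The group $\O(2)$ acts by reparametrization, with $R\gamma(s)=\bar\gamma(s)=\gamma(-s)$. Hence $R$ acts as an involution on the $S^1$-equivariant cohomology of invariant pairs.

By a \emph{critical manifold} we mean a connected component $C$ of the set of non-constant closed geodesics. If these have length $\ell$, then $C$ is identified with a component $Y$ of the fixed set of the time-$\ell$ map. Every stratum arises in this way. We write $r(C),\nu(C),A_C$ for the data of $Y$. Then $H^*_{S^1}(C)=A_C$, and the generator of $H^2(BS^1)$ acts as a non-zero multiple of $u$; we denote it by $u$ as well. We write $C_k$ for the critical manifold containing the $k$-th iterates of the elements of $C$. Its stratum contains $Y$.

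\begin{thm}[Radeschi--Wilking \cite{RW}]\label{thm:RW}
The energy functional of a simply connected Besse manifold is Morse--Bott, and it is perfect for the rational $S^1$-equivariant cohomology of $(\Lambda,M)$. That is, as graded vector spaces,
\[
H^*_{S^1}(\Lambda,M)\cong\bigoplus_C H^{*-\ind C}_{S^1}(C;\mathfrak o_C),
\]
where $\mathfrak o_C$ is the orientation system of the negative bundle of $C$.
\end{thm}

For the Fubini--Study metric on $\CP^n$, the critical manifolds are the sets of $m$-fold iterates of prime geodesics, $m\ge1$. The $m$-th one has index $2n(m-1)+1$, and its quotient by $S^1$ is the manifold of ordered pairs of orthogonal lines in $\C^{n+1}$, with Poincar\'e polynomial $[n][n+1]$ (see \cite{Zi77}). A homotopy equivalence $M\to\CP^n$ induces an $\O(2)$-equivariant map of loop spaces which is a homotopy equivalence. Consequently $H^*_{S^1}(\Lambda,M)$, with its involution $R$, is the same as for $\CP^n$. In particular it is concentrated in odd degrees.

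\section{The gauge group}\label{s:gauge}

Let $Q\to M$ be the principal circle bundle with Euler class $x$. Its total space is simply connected. Choose a connection form $\theta$ with integral one on the fibres. The gauge group $\G=W^{1,2}(S^1,S^1)$ acts on the loops in $Q$, with quotient $\Lambda$.

In \cite{AS} the energy of $M$ is replaced by the gauge invariant functional $\int|\dot{\tilde\gamma}+\underline\phi|^2$, where $\tilde\gamma$ is a loop in $Q$ and $\phi$ is a gauge field. Its minimum in $\phi$ is attained at $\phi=-\theta(\dot{\tilde\gamma})$ and equals the energy of the projected loop. The number
\[
a=-\int\phi=\int\tilde\gamma^*\theta
\]
is not gauge invariant: a gauge transformation of degree $j$ changes it by $j$. Dividing by the identity component of $\G$ only, we obtain the infinite cyclic cover
\[
\hat\Lambda=\Big\{(\gamma,a)\in\Lambda\times\R\ \Big|\ a=\int\tilde\gamma^*\theta\ \text{ for some closed lift }\tilde\gamma\text{ of }\gamma\Big\}.
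\]
Rotations of the loop fix $a$, and $R(\gamma,a)=(\bar\gamma,-a)$. On the double cover $\Lambda_2=\hat\Lambda/2\Z$ the deck involution $a\mapsto a+1$ commutes with $\O(2)$.

For an $\O(2)$-invariant pair $(U,V)$ in $\Lambda$, let $H_\pm(U,V)$ be the $\pm1$-eigenspace of the deck involution in the $S^1$-equivariant cohomology of the preimage of $(U,V)$ in $\Lambda_2$. These are graded $\Q[u]$-modules with an involution $R$ which anticommutes with $u$. Of course $H_+=H^*_{S^1}$.

\begin{lem}\label{lem:vanishing}
We have $H_-(\Lambda)=0$. Hence $H_-(\Lambda,M)$ is the free $\Q[u]$-module $\Q[x,u]/(x^{n+1})$ with degrees raised by one, and $R(x^iu^j)=(-1)^jx^iu^j$.
\end{lem}
\begin{proof}
Let $\Omega_2\subset\Lambda_2$ be the preimage of the loops based at a point $p$. The fibre of $Q$ over $p$ is contractible in $Q$. Projecting a contraction, we obtain a path $(\gamma_\kappa,a_\kappa)$ of based loops in $\hat\Lambda$ from $(p,0)$ to $(p,1)$. The concatenations
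\[
(\gamma,a)\mapsto(\gamma*\gamma_\kappa,\,a+a_\kappa)
\]
show that the deck involution of $\Omega_2$ is homotopic to the identity. So $\Omega_2$ has no anti-invariant cohomology. The spectral sequences of the evaluation $\Lambda_2\to M$ and of the Borel construction give $H_-(\Lambda)=0$.

The preimage of $M$ consists of two copies of $M$, on which $\O(2)$ acts trivially. The second assertion follows from the exact sequence of the pair.
\end{proof}

\begin{lem}\label{lem:w}
Every critical manifold $C$ admits a continuous function $a:C\to\R$ with $(c,a(c))\in\hat\Lambda$. If $RC=C$, then
\[
w(C)=a(c)+a(\bar c)
\]
is an integer whose parity depends only on $C$, and $w(C_k)\equiv k\,w(C)\pmod 2$.
\end{lem}
\begin{proof}
Choose $m$ such that the stratum of $C_m$ is $X$. Since $X$ is simply connected, $C_m$ admits such a function $a_m$. The holonomy of $c^m$ is the $m$-th power of that of $c$. Hence $a_m(c^m)/m$, up to a constant in $\frac1m\Z$, is the required function on the connected manifold $C$.

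The function $a$ is unique up to an integer constant, and $a(c)+a(\bar c)$ is continuous and integer valued. Finally, the function on $C_k$ restricts to $ka$ plus an integer constant on the iterates of $C$.
\end{proof}

The next lemma is proved in Appendix \ref{app}. The parity of the index is known in greater generality \cite{Wi,RW}, as is orientability for spin manifolds \cite{RW}.

\begin{lem}\label{lem:sign}
Every critical manifold $C$ has odd index $2d(C)+1$, and its negative bundle is orientable. If $RC=C$, set $\varepsilon(C)=1$ or $-1$ according to whether $R$ preserves or reverses the orientation of this bundle. Among such $C$, the sign $\varepsilon(C)(-1)^{d(C)}$ depends only on the parity of $w(C)$.
\end{lem}

By Theorem \ref{thm:RW} and the discussion following it, this implies
\begin{equation}\label{eq:even}
A_Y\text{ is concentrated in even degrees for every stratum }Y.
\end{equation}

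We also need Bott's iteration formula \cite{Bo}, in the form given in \cite[Chapter 8]{Lo}. If the Poincar\'e map of $c$ is conjugate to a unitary map, there are real rotation numbers $\vartheta_1,\dots,\vartheta_{2n-1}$ such that its eigenvalues are $e^{2\pi i\vartheta_j}$ and
\[
\ind(c^k)=\sum_j\big(2\lceil k\vartheta_j\rceil-1\big).
\]
For $c\in C$, exactly $\nu(C)$ of the $\vartheta_j$ are not integers. Writing $\eta_j=\lceil\vartheta_j\rceil-\vartheta_j\in(0,1)$ for those, we get
\begin{equation}\label{eq:iteration}
d(C_k)+n=k\big(d(C)+n\big)-\sum_{j=1}^{\nu(C)}\lfloor k\eta_j\rfloor .
\end{equation}

\section{Time reversal}\label{s:reversal}

Let $b<b'$ be positive regular values of the energy with one critical value between them. By Lemma \ref{lem:w}, the double cover is trivial over each critical manifold. Equivariant Morse--Bott theory and Lemma \ref{lem:sign} then give
\begin{equation}\label{eq:layer}
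H_\pm(\Lambda^{b'},\Lambda^b)=\bigoplus_C U_C^\pm\cdot A_C .
\end{equation}
Here $C$ runs over the critical manifolds at that level, and the Thom class $U^\pm_C$ has degree $2d(C)+1$. If $RC=C$, then $R$ maps the sheet $\{(c,a(c))\}$ to its translate by $-w(C)$. Therefore
\begin{equation}\label{eq:thom}
RU^+_C=\varepsilon(C)\,U^+_C,\qquad RU^-_C=\varepsilon(C)(-1)^{w(C)}\,U^-_C .
\end{equation}

By \eqref{eq:even}, all the groups \eqref{eq:layer} are concentrated in odd degrees. So the exact sequences of triples of sublevel sets split into short exact sequences. Passing to the inverse limit, along surjective maps, we obtain
\begin{equation}\label{eq:ses}
0\to H_\pm(\Lambda,\Lambda^{b'})\to H_\pm(\Lambda,\Lambda^b)\to H_\pm(\Lambda^{b'},\Lambda^b)\to0 .
\end{equation}

\begin{prop}\label{prop:reversal}
Let $C$ be a critical manifold. Then $RC=C$ and $\varepsilon(C)=(-1)^{w(C)}$. If $A_C=A_C^+\oplus A_C^-$ is the splitting into eigenspaces of $R$, then multiplication by $u$ is an isomorphism $A_C^+\to A^-_C$. In particular $r(C)$ is odd.
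\end{prop}
\begin{proof}
Put $F^b=H_-(\Lambda,\Lambda^b)$ and $V^b=F^b/uF^b$. By \eqref{eq:ses}, $F^b$ is a graded submodule of finite codimension in $H_-(\Lambda,M)$. By Lemma \ref{lem:vanishing} it is therefore free of rank $n+1$, and $\dim V^b=n+1$.

Let $T(\cdot)$ denote the graded trace of $R$. Since $R$ anticommutes with $u$, we have $T(V^b)=(1+t)T(F^b)$. For $A=H_-(\Lambda^{b'},\Lambda^b)$ this gives the identity of polynomials
\[
T(V^b)-T(V^{b'})=(1+t)\,T(A).
\]
The trace of $R$ on $A$ is zero. Indeed, summands of \eqref{eq:layer} which are interchanged contribute nothing. By \eqref{eq:even}, an invariant summand contributes, up to sign, the Lefschetz number of $R$ on $C/S^1$. This number vanishes because $R$ has no fixed points there.

Setting $t=1$, we see that the trace of $R$ on $V^b$ does not depend on $b$. For small $b$ it is $n+1$, by Lemma \ref{lem:vanishing}. An involution of trace $n+1$ on a space of dimension $n+1$ is the identity. Hence $R$ is the identity on every $V^b$, and so on its quotient $A/uA$.

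It follows that $R$ does not interchange two summands of \eqref{eq:layer}, and that it fixes each $U_C^-$. Together with \eqref{eq:thom}, this proves the first two assertions.

It also follows that $R$ is the identity on $A_C/uA_C$, so that $A_C^-=uA_C^+$. The vanishing of the Lefschetz number gives $\dim A_C^+=\dim A_C^-$. Thus $u:A_C^+\to A_C^-$ is bijective. If $r(C)$ were even, $u^{r(C)}$ would be a non-zero element of its kernel.
\end{proof}

Let $B_C(t)$ be the Poincar\'e polynomial of $A_C^+$. It has constant term one, degree $r(C)-1$ and leading coefficient one. The Poincar\'e polynomial of $A_C$ is $(1+t)B_C$, and the graded trace of $R$ on $A_C$ is $(1-t)B_C$. We set
\[
B_n(t)=\frac{[n][n+1]}{1+t},
\]
which is a polynomial of degree $2n-2$.

\begin{prop}\label{prop:series}
For $\iota\in\{0,1\}$ we have
\begin{equation}\label{eq:series}
\sum_{w(C)\,\equiv\,1+\iota\ (\mathrm{mod}\ 2)}t^{d(C)}B_C(t)=\frac{t^{n\iota}\,B_n(t)}{1-t^{2n}},
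\end{equation}
and every $C$ occurring in this sum satisfies $d(C)\equiv n\iota\pmod2$.
\end{prop}
\begin{proof}
By \eqref{eq:thom}, \eqref{eq:ses} and Proposition \ref{prop:reversal}, the graded traces of $R$ on $H_-(\Lambda,M)$ and on $H_+(\Lambda,M)$ are
\[
(1-t)\sum_Ct^{d(C)}B_C\qquad\text{and}\qquad(1-t)\sum_C(-1)^{w(C)}t^{d(C)}B_C .
\]
Both are the same for $M$ as for $\CP^n$: the first by Lemma \ref{lem:vanishing}, the second by Section \ref{s:besse}. Taking their sum and difference, we see that the left-hand side of \eqref{eq:series} can be computed with the Fubini--Study metric.

There a prime geodesic is an equator of a projective line. Its holonomy is $-1$, so $w$ is odd. Thus the $m$-th critical manifold has $w\equiv m$, $d=n(m-1)$ and $B_C=B_n$. This proves \eqref{eq:series}.

Since $\varepsilon(C)=(-1)^{w(C)}$, Lemma \ref{lem:sign} shows that all $C$ in one sum have the same parity of $d(C)$. By \eqref{eq:series}, the smallest value of $d(C)$ in that sum is $n\iota$.
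\end{proof}

In particular, exactly one critical manifold has index one. We call it $C_{\min}$; it occurs in the sum with $\iota=0$.

\begin{lem}\label{lem:zoll}
If $\nu(C_{\min})=0$, then $M$ is Zoll.
\end{lem}
\begin{proof}
The stratum of $C_{\min}$ is $X$, so every prime closed geodesic $c$ has an iterate $c^k$ in $C_{\min}$. We have $\ind(c)\le\ind(c^k)=1$, and all indices are odd. Hence $c\in C_{\min}$.
\end{proof}

\begin{rem}
This already proves Theorem \ref{thm:main} for $n=2$. Indeed, $B_2=1+t+t^2$, and all $d(C)$ in the sum with $\iota=0$ are even. So the term $t$ in \eqref{eq:series} comes from $C_{\min}$. Hence $r(C_{\min})\ge2$. Being odd, it equals $3$, and $\nu(C_{\min})=0$.
\end{rem}

The right-hand side of \eqref{eq:series} consists of consecutive \emph{blocks} of $2n$ coefficients. Each block lists the $2n-1$ coefficients of $B_n$, followed by a zero. We number the positions in a block by $0,\dots,2n-1$.

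\begin{dfn}
The \emph{offset} $o(C)\in\{0,\dots,2n-1\}$ is the position of $t^{d(C)}$ in its block, that is,
\[
o(C)\equiv d(C)+n-n\,w(C)\pmod{2n}.
\]
\end{dfn}

By Proposition \ref{prop:series}, \emph{every offset is even}. By Lemma \ref{lem:w} and \eqref{eq:iteration},
\begin{equation}\label{eq:offset}
o(C_k)\equiv k\,o(C)-\sum_{j=1}^{\nu(C)}\lfloor k\eta_j\rfloor\pmod{2n}.
\end{equation}

\section{Standard strata}\label{s:standard}

\begin{dfn}
A stratum $Y$, or a critical manifold with stratum $Y$, is \emph{standard} if the restriction $A_X\to A_Y$ is surjective.
\end{dfn}

\begin{lem}\label{lem:primepower}
If $g\in\T$ is trivial or has prime power order, then every component $Y$ of $X^g$ is standard.
\end{lem}
\begin{proof}
We use equivariant $K$-theory. Write the representation ring of $\T$ as $\Z[q^{\pm1}]$. Then $K^0_\T(X)$ is a finitely generated $\Z[q^{\pm1}]$-module \cite{Se}.

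Let $\mathcal L$ be the pullback to $X$ of the line bundle associated with $Q$. Parallel transport lifts the geodesic flow to $\mathcal L$. The time-$L$ map of this lift is multiplication by the holonomy, a flow-invariant function which has a continuous logarithm by Lemma \ref{lem:w}. Correcting the lift by the corresponding rotation makes $\mathcal L$ a $\T$-equivariant bundle.

By \eqref{eq:HX} and the Atiyah--Hirzebruch spectral sequence, $\mathcal L$ generates the ring $K^0(X)$. Let $S\subset K^0_\T(X)$ be the subring generated by $q^{\pm1}$ and $\mathcal L^{\pm1}$. The exact Gysin sequence
\[
K^0_\T(X)\xrightarrow{\,1-q\,}K^0_\T(X)\longrightarrow K^0(X)
\]
shows that $K^0_\T(X)=S+(1-q)K^0_\T(X)$. By Nakayama's lemma there is $\varphi\in\Z[q^{\pm1}]$ with $\varphi(1)=1$ and $\varphi\cdot K^0_\T(X)\subset S$.

Put $\omega=q(g)$. Then $\varphi(\omega)\ne0$. This is clear for $\omega=1$. If $\omega$ has order $p^j>1$, its cyclotomic polynomial takes the value $p$ at $1$, and so cannot divide $\varphi$.

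For a locally free circle action on a closed manifold, the equivariant Chern character is a ring isomorphism
\[
K^0_\T(X)\otimes\C\cong\bigoplus_{h\in\T}H^{\rm even}(X^h/\T;\C)
\]
(see \cite{AR}). Its component on $X^h$ sends a bundle to $\sum_\lambda\lambda\,\mathrm{ch}(E_\lambda)$, where the $E_\lambda$ are the eigenbundles of $h$. By \eqref{eq:even}, the component on $Y\subset X^g$ is therefore a surjection onto $A_Y\otimes\C$.

This surjection maps $q$ to $\omega e^{u}$ and $\mathcal L$ to a constant multiple of $e^{c_1(\mathcal L)}$, where $c_1(\mathcal L)\in A_X$. Hence it maps $S$ into the image of $A_X\otimes\C$. It maps $\varphi$ to a unit, because $\varphi(\omega)\ne0$. The claim follows.
\end{proof}

By \eqref{eq:even}, \eqref{eq:HX} and the Gysin sequence, $A_X/uA_X=H^{\rm even}(X)=\Q[x]/(x^n)$. By Proposition \ref{prop:reversal}, $x$ lifts to an $R$-invariant class $z\in A_X$. Thus $A_X$ is generated by $z$ and $u$.

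\begin{lem}\label{lem:ci}
If $Y$ is standard, then $A_Y$ has Poincar\'e polynomial $[\alpha][\beta]$, where $1\le\alpha\le\beta\le n+1$ and $\alpha+\beta=r(Y)+2$. Moreover, $\alpha\ge2$ if and only if $z|_Y\ne0$. For $Y=X$ we have $(\alpha,\beta)=(n,n+1)$.
\end{lem}
\begin{proof}
A graded quotient of $\Q[z,u]$ which satisfies Poincar\'e duality is a complete intersection \cite[Corollary 21.20]{Ei}. So $A_Y$ is defined by two coprime forms, of polynomial degrees $\alpha\le\beta$ with $\alpha+\beta-2=r(Y)$.

For $Y=X$, the dimension $n$ of $A_X/uA_X$ is one of these degrees, and their sum is $2n+1$. Hence $(\alpha,\beta)=(n,n+1)$. The ideal of any standard $Y$ contains these two coprime forms, which forces $\beta\le n+1$.

Finally, $u|_Y\ne0$, and $z$ and $u$ lie in different eigenspaces of $R$. So there is a linear relation between them on $Y$ if and only if $z|_Y=0$.
\end{proof}

Since $r(C)$ is odd, for a standard $C$ we can write $\{\alpha,\beta\}=\{2e(C),f(C)\}$ with $f(C)$ odd. Then
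\begin{equation}\label{eq:B}
B_C=[e(C)]_{t^2}\,[f(C)].
\end{equation}

\begin{lem}\label{lem:nojump}
Let $C$ be a standard critical manifold with $z|_C\ne0$.
\begin{enumerate}[i)]
\item We have $o(C)\le\nu(C)$.
\item If $0<\nu(C)<n$ and all strata containing the stratum of $C$ are standard, then $0<o(C)<\nu(C)$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $f(C)\ge3$. By \eqref{eq:B}, all coefficients of $B_C$ in degrees $0,\dots,r(C)-1$ are positive. The last coefficient of each block is zero, so $o(C)+r(C)-1\le2n-2$. This is i).

For ii), write $\nu=\nu(C)$. Each $C_k$ is standard and has $z|_{C_k}\ne0$. By i),
\[
o(C_k)\le\nu(C_k)\le\nu\qquad\text{for all }k\ge1 .
\]
Suppose that $o(C)=0$. The sum $\sum_j\lfloor k\eta_j\rfloor$ vanishes for $k=1$, is unbounded, and increases by at most $\nu$ at each step. At the first $k$ for which it is positive, \eqref{eq:offset} gives $o(C_k)\ge2n-\nu>\nu$. This is a contradiction.

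Suppose that $o(C)=\nu$. Then \eqref{eq:offset} reads
\[
o(C_k)\equiv\sum_j\lceil k(1-\eta_j)\rceil\pmod{2n}.
\]
This sum equals $\nu$ for $k=1$, is unbounded, and increases by at most $\nu$ at each step. Its first value greater than $\nu$ is at most $2\nu<2n$. So $o(C_k)>\nu$ for that $k$, again a contradiction.
\end{proof}

\begin{prop}\label{prop:criterion}
If all strata are standard, then $M$ is Zoll.
\end{prop}
\begin{proof}
Write $\{n,n+1\}=\{2e_n,f_n\}$ with $f_n$ odd. Multiplying \eqref{eq:series} for $\iota=0$ by $1-t$ and using \eqref{eq:B}, we get
\[
\sum_{w(C)\text{ odd}}t^{d(C)}\,[e(C)]_{t^2}\,\big(1-t^{f(C)}\big)=\frac{[e_n]_{t^2}\,(1-t^{f_n})}{1-t^{2n}} .
\]
All the $d(C)$ in this sum are even. Comparing the odd powers of $t$ therefore gives
\[
\sum_{w(C)\text{ odd}}t^{d(C)+f(C)}\,[e(C)]_{t^2}=\frac{t^{f_n}\,[e_n]_{t^2}}{1-t^{2n}} .
\]
All terms on the left have non-negative coefficients. Hence $f(C_{\min})\ge f_n\ge\max\{n,3\}$.

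By Lemma \ref{lem:ci}, this implies $z|_{C_{\min}}\ne0$ and $r(C_{\min})\ge n$. In particular $\nu(C_{\min})<n$. Since $o(C_{\min})=0$, Lemma \ref{lem:nojump}\,ii) forces $\nu(C_{\min})=0$. We conclude by Lemma \ref{lem:zoll}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:main2}}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $g\in\T$ have order $k>1$, with $X^g\ne\emptyset$. Then $X^g$ consists of the vectors tangent to geodesics whose multiplicity is divisible by $k$.

In case i), $k$ is a prime power. In case ii), let $p$ be a prime divisor of $k$. Only one multiplicity is divisible by $p$, so $X^g$ is also the fixed set of an element of order $p$. In both cases all strata are standard by Lemma \ref{lem:primepower}, and Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A stratum with $r=1$ is standard, since its algebra is $\Q[u]/(u^2)$. A maximal proper stratum is a component of the fixed set of an element of prime order, so it is standard by Lemma \ref{lem:primepower}. Recall that $r$ is always odd. Therefore, if no proper stratum has $r\ge5$, then all strata are standard and Proposition \ref{prop:criterion} applies.

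Proper strata have $r\le2n-3$. This settles the cases $n=2$ and $n=3$.

\smallskip
\textbf{Step 1: For $n\ge4$ no stratum has $r=2n-3$.} Such a stratum would be maximal, hence standard. In Lemma \ref{lem:ci} it would have $\alpha\ge(2n-1)-(n+1)\ge2$, so $z$ would not vanish on it. Let $C$ be a critical manifold with this stratum. Then $\nu(C)=2$, and Lemma \ref{lem:nojump}\,ii) gives $o(C)=1$. But offsets are even. This settles the case $n=4$.

\smallskip
\textbf{Step 2: For $n=5$ no stratum has $r=5$.} By Step 1, a critical manifold $C$ with $r(C)=5$ has a maximal stratum, so it is standard. There are two possibilities.
\begin{enumerate}[(a)]
\item $z|_C\ne0$. Then the coefficient of $t$ in $B_C$ is one. Moreover $o(C)=2$, by Lemma \ref{lem:nojump}\,ii) and because offsets are even.
\item $z|_C=0$. Then $B_C=1+t^2+t^4$.
\end{enumerate}
Assume that such a critical manifold $C'$ exists, and consider the block of \eqref{eq:series} which contains $t^{d(C')}$. Its coefficients in positions $0,\dots,9$ are
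\[
1,\ 1,\ 2,\ 2,\ 3,\ 2,\ 2,\ 1,\ 1,\ 0 .
\]
A critical manifold with stratum $X$ has offset zero and fills a whole block, so none contributes here. The odd positions can thus only receive contributions from critical manifolds of type (a) and from those with $r=3$. The latter have $B_C=1+bt+t^2$ for some $b\ge0$.

Position $1$ must come from a critical manifold with $r=3$ and offset $0$, which also contributes to position $2$. Every contribution to position $3$ comes from a critical manifold with offset $2$. Only one unit is left in position $2$, so this block contains exactly one critical manifold with offset $2$. It contributes $2$ to position $3$, so it is not of type (a). Hence type (a) does not occur in this block.

It follows that positions $1,3,5,7$ come from critical manifolds with $r=3$ and offsets $0,2,4,6$. These exhaust the coefficients in positions $0,2,6,8$. So $C'$ is of type (b) and has offset $4$. But then it also contributes to position $6$, a contradiction.
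\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By the Bott--Samelson theorem, the manifolds in question have the integral cohomology ring of a sphere of dimension at least four, or of $\CP^n$ with $2\le n\le5$. In the first case they are topological spheres, and \cite{RW} applies. In the second case the classifying map of a generator of $H^2$ compresses to a homotopy equivalence with $\CP^n$, and Theorem \ref{thm:main} applies.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:sign}}\label{app}

Let $C$ consist of geodesics of length $\ell$, parametrized by arclength $s\in\R/\ell\Z$. Let $c_b$, $b\in[0,1]$, be a path in $C$ which projects to a smooth loop in $X/R$. Then either $c_1=c_0$ or $c_1=\bar c_0$. Gluing the ends of $[0,1]\times\R/\ell\Z$ accordingly, we obtain a torus or a Klein bottle $\Sigma$ and a smooth map $F:\Sigma\to M$.

The negative spaces along the path, glued by the identity or by $R$, form a vector bundle over a circle. We compute its \emph{sign}, which is $+1$ if the bundle is orientable and $-1$ otherwise.

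\smallskip
\textbf{Step 1: Frames.} Choose closed lifts of the $c_b$ to $Q$, continuously in $b$, on which $\theta$ has integral $a(c_b)$. In the torus case the two end lifts differ by a gauge transformation of degree zero, so $F^*x=0$. In the Klein bottle case, the lift of $c_1$ and the reversed lift of $c_0$ differ by a gauge transformation of degree $w(C)$. So $F^*x\in H^2(\Sigma;\Z)=\Z_2$ is the parity of $w(C)$.

Split $F^*TM=\tau\oplus V$, where $\tau$ is the line bundle tangent to the geodesics. The class $w_1(V)=w_1(\tau)$ is pulled back from the circle, so its square is zero. Hence $w_2(V)=F^*w_2(M)$, and $w_2(M)$ is a multiple of $x$ modulo two.

Real vector bundles of rank at least three over a closed surface are classified by $w_1$ and $w_2$. In the torus case $V$ is therefore trivial. In the Klein bottle case $V$ is isomorphic to one of
\[
\tau\oplus\R^{2n-2},\qquad\tau\oplus\lambda\oplus\lambda\oplus\R^{2n-4},
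\]
and which one depends only on the parity of $w(C)$. Here $\lambda$ is a line bundle which is non-trivial along the geodesics, so that $w_1(\lambda)^2\ne0$.

Thus there are orthonormal frames in which normal fields along $c_b$ become functions $\xi:\R\to\R^{2n-1}$ with $\xi(s+\ell)=D\xi(s)$. In the torus case $D=I$, and the gluing map is the identity. In the Klein bottle case the gluing map is $\xi(s)\mapsto D'\xi(-s)$. Here $D$ and $D'$ are diagonal matrices with entries $\pm1$ which depend only on the parity of $w(C)$, and $D$ has zero or two entries $-1$.

\smallskip
\textbf{Step 2: A first order form.} The Hessian of the energy splits into a non-negative tangential part and, up to a positive factor, the normal part
\[
h_b(\xi)=\int_0^\ell\big(|\nabla\xi|^2-\langle P_b\xi,\xi\rangle\big)\,ds,\qquad\nabla\xi=\xi'+\Gamma_b\xi .
\]
Here $P_b$ is the curvature operator along $c_b$. For $\zeta=\xi+i\eta$ with values in $\C^{2n-1}$ and $\zeta(s+\ell)=D\zeta(s)$, put
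\[
\mathfrak q_b(\zeta)=\int_0^\ell\big(2\langle\eta,\nabla\xi\rangle-|\eta|^2-\langle P_b\xi,\xi\rangle\big)\,ds=\int_0^\ell\langle i\zeta'+S_b\zeta,\zeta\rangle\,ds ,
\]
where $S_b(s)$ is a real symmetric operator. The equation $i\zeta'+S_b\zeta=0$ is the Jacobi equation.

Let $\rho$ be the identity in the torus case, and the antilinear involution $\rho\zeta(s)=D'\overline{\zeta(-s)}$ in the Klein bottle case. Then $\mathfrak q_1\circ\rho=\mathfrak q_0$.

For $\kappa\in[0,1]$ set $\mathfrak q_b^\kappa(\zeta)=\mathfrak q_b(\Psi^\kappa\zeta)$, with $\Psi$ as in Lemma \ref{lem:unitary}. Since the powers $\Psi^\kappa$ are symplectic, we have
\[
\mathfrak q_b^\kappa(\zeta)=\int_0^\ell\langle i\zeta'+S^\kappa_b\zeta,\zeta\rangle\,ds
\]
with $S_b^\kappa$ symmetric. The nullity of these forms does not depend on $(b,\kappa)$, and $\mathfrak q_1^\kappa\circ\rho=\mathfrak q_0^\kappa$. For $\kappa=1$ the solutions of $i\zeta'+S_b^1\zeta=0$ have constant norm. So $iS^1_b$ is skew-symmetric, that is, $S_b^1$ is complex linear.

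By compactness and the constancy of the nullity, the forms $\mathfrak q_b^\kappa+\delta\|\cdot\|_{L^2}^2$ are all non-degenerate for small $\delta>0$.

\smallskip
\textbf{Step 3: Reduction to finite dimensions.} Let $W_N$ be the space of those $\zeta$ which involve only the frequencies $e^{2\pi ijs/\ell}$ with $|j|\le N$. Here $j$ is an integer or a half-integer according to the entry of $D$. We have $W_N=U_N\oplus iU_N$, where $U_N$ consists of the real-valued elements. Both summands are $\rho$-invariant, and $\dim U_N$ is odd. The $L^2$-projection $\Pi$ onto $W_N$ commutes with $d/ds$.

For large $N$, the restrictions of $\mathfrak q_b^\kappa+\delta\|\cdot\|^2_{L^2}$ to $W_N$ are all non-degenerate. Otherwise we would find null vectors of unit $L^2$-norm for a sequence $N\to\infty$. They would be bounded in $W^{1,2}$, and a subsequence would converge in $L^2$ to a non-zero null vector of one of the unrestricted forms.

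The negative eigenspaces of the restricted forms, glued by $\rho$, thus form vector bundles over the circle whose rank $\mu$ and sign do not depend on $\kappa$. For $\kappa=1$ they are complex subspaces. So $\mu$ is even, and the sign is
\begin{equation}\label{eq:complexsign}
+1\ \text{ in the torus case},\qquad(-1)^{\mu/2}\ \text{ in the Klein bottle case}.
\end{equation}

\smallskip
\textbf{Step 4: Comparison with the Hessian.} For $\kappa=0$ the form is negative definite on $iU_N$. The orthogonal complement of $iU_N$ with respect to the form projects isomorphically onto $U_N$. There the form becomes
\[
\tilde h_b(\xi)=\frac{1}{1-\delta}\|\Pi\nabla\xi\|^2_{L^2}-\int_0^\ell\langle P_b\xi,\xi\rangle\,ds+\delta\|\xi\|^2_{L^2}.
\]
For $\xi\in U_N$ we have
\[
\|\nabla\xi\|_{L^2}^2-\|\Pi\nabla\xi\|^2_{L^2}=\|(1-\Pi)\Gamma_b\xi\|^2_{L^2}\le\mathrm{const}\cdot N^{-2}\|\xi\|^2_{W^{1,2}} .
\]
Hence, as $N\to\infty$, the form $\tilde h_b$ differs by $o(1)\|\xi\|^2_{W^{1,2}}$ from
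\[
h_b(\xi)+\delta\|\xi\|^2_{L^2}+\tfrac{\delta}{1-\delta}\|\nabla\xi\|^2_{L^2} .
\]

Let $E_b$ be the sum of the negative $L^2$-eigenspaces of $h_b$. These spaces form the negative bundle of $C$ along the path. Take first $\delta$ small and then $N$ large. Then $\tilde h_b$ is negative definite on $\Pi E_b\cong E_b$ and positive definite on $U_N\cap E_b^\perp$. So $\Pi E_b$ is a maximal negative subspace of $\tilde h_b$.

The bundle of Step 3 is therefore isomorphic to the direct sum of the negative bundle of $C$ and the bundle with fibre $iU_N$ glued by $\rho$. In particular
\[
\mu=\ind C+\dim U_N .
\]
Since $\mu$ is even and $\dim U_N$ is odd, $\ind C$ is odd. In the torus case, \eqref{eq:complexsign} shows that the negative bundle of $C$ is orientable along the loop. As the loop was arbitrary, it is orientable over $C$. In the Klein bottle case, \eqref{eq:complexsign} gives
\[
\varepsilon(C)\,(-1)^{d(C)}=(-1)^{(1+\dim U_N)/2}\det\big(\rho|_{iU_N}\big).
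\]
The right-hand side depends only on $N$, $D$ and $D'$. Given two $R$-invariant critical manifolds with the same parity of $w$, we may use the same $D$ and $D'$ and the same large $N$ for both. This completes the proof. \qed

\end{document}
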